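\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[a4paper,margin=24mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Om}{\Omega}
\newcommand{\oO}{\overline\Omega}
\newcommand{\pO}{\partial\Omega}
\newcommand{\into}{\int_\Omega}
\newcommand{\Tm}{T_{\max}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\sE}{\mathscr E}
\newcommand{\sD}{\mathscr D}
\newcommand{\sF}{\mathscr F}
\newcommand{\sG}{\mathscr G}
\newcommand{\sI}{\mathscr I}
\newcommand{\sO}{\mathscr O}
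\newcommand{\sP}{\mathscr P}
\newcommand{\sQ}{\mathscr Q}

\title{Global existence at mass $4\pi$ and finite-time blow-up above it\\ for the two-dimensional Keller-Segel-Navier-Stokes system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the fully parabolic Keller-Segel system, coupled through buoyancy to the Navier-Stokes equations, in a smooth bounded planar domain. Du, Wang and Zhang recently proved that solutions of mass $m<4\pi$ are global and bounded, and left the case $m=4\pi$ open.

We show that, for every domain and every gravitational potential, all solutions of mass $m$ are global if and only if $m\le4\pi$. For each $m>4\pi$ and each initial velocity there are smooth data that blow up in finite time, and for $4\pi<m<8\pi$ this happens whenever the initial free energy is sufficiently negative. We also show that boundedness does not extend to $m=4\pi$: every domain with positive boundary curvature carries unbounded global solutions of that mass with the fluid at rest. To our knowledge, all three results are new even without the fluid.

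The main tool is a weighted $L^2$ estimate for the density, with a weight that vanishes at a single boundary point. It controls the fluid coupling through Hardy's inequality, and it yields a logarithmic energy-dissipation inequality without any symmetry assumption.\\[2mm]
\noindent\textbf{2020 Mathematics Subject Classification.} 92C17, 35Q35, 35Q92, 35B44, 35A09.\par
\noindent\textbf{Keywords.} Keller-Segel-Navier-Stokes system, critical mass, global existence, finite-time blow-up.
\end{abstract}

\section{Introduction}

The Keller-Segel model \cite{KS} describes cells that diffuse and move towards a chemical which they produce themselves. In two dimensions the total mass $m$ of the population decides whether diffusion can always prevent collapse. In a smooth bounded domain the relevant value is $4\pi$, the mass needed to form an aggregate at the boundary.

When the cells live in a viscous fluid and act on it by their weight, the free energy of the model is no longer monotone. Winkler \cite{W20} constructed global generalized solutions of the coupled system for $m<2\pi$. Du, Wang and Zhang \cite{DWZ} then obtained global bounded classical solutions for all $m<4\pi$. Two questions remain. The first, raised in \cite[Remark 1.3]{DWZ}, is what happens at $m=4\pi$. The second is whether singularities really form above $4\pi$. The examples in \cite[Remark 1.2]{DWZ} have the fluid at rest, and they are only known to become unbounded in finite or infinite time. This paper treats both questions.

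\subsection{Critical mass and blow-up without fluid}

Let $\Om\subset\R^2$ be a bounded domain with smooth boundary and outward normal $\nu$. The problem
\begin{equation}\label{KS}
n_t=\Delta n-\nabla\cdot(n\nabla c),\quad c_t=\Delta c-c+n\quad\text{in }\Om,\qquad \partial_\nu n=\partial_\nu c=0\quad\text{on }\pO
\end{equation}
satisfies $\frac d{dt}\sE=-\sD$, where
\begin{align}
\sE(n,c)&:=\into n\ln n-\into nc+\frac12\into\left(|\nabla c|^2+c^2\right),\label{E}\\
\sD(n,c)&:=\into n|\nabla(\ln n-c)|^2+\into|\Delta c-c+n|^2.\label{D}
\end{align}
Nagai, Senba and Yoshida \cite{NSY} used this identity to prove boundedness for $m<4\pi$. Horstmann and Wang \cite{HW} found unbounded solutions for $m\in(4\pi,\infty)\setminus4\pi\mathbb N$ in simply connected domains. Their argument does not decide whether the blow-up time is finite.

The finite-time blow-up results for \eqref{KS} that we know of rely on radial symmetry. Herrero and Vel\'azquez \cite{HV} constructed a collapsing solution in a disk. Winkler \cite{W13} introduced inequalities of the form $-\sE\le C(1+\sD^\theta)$, $\theta<1$, for radial functions in higher dimensions. Mizoguchi and Winkler \cite{MW} proved such an inequality in a disk, which gives radial blow-up for $m>8\pi$. Mao, Liu and Li \cite{MLL} recently sharpened it to a logarithmic bound. Fuest and Lankeit \cite{FL} obtained blow-up at the corner of a sector. None of these results covers a general smooth domain, or the range $4\pi<m\le8\pi$ in a disk.

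At the critical mass, Hosono \cite{Ho} proved global existence in the whole plane, where the threshold is $8\pi$, and noted that the Neumann problem was open. More is known when the signal equation is elliptic. Nagai \cite{Na} proved nonradial finite-time blow-up in that case. For the J\"ager-Luckhaus model in a disk, Choi and Seo \cite{CS} showed that solutions of mass $4\pi$ are global and generically unbounded.

\subsection{The influence of the fluid}

Fluid transport can prevent chemotactic blow-up. This is known for suitable prescribed flows \cite{KX} and for buoyancy-driven Darcy flows \cite{HKY}. Blow-up in a coupled system therefore does not follow from blow-up in \eqref{KS}. For Navier-Stokes coupling with an elliptic signal equation, Wang, Wei and Zhang \cite{WWZ} proved global existence in $\R^2$ for $m\le8\pi$, and Li and Zhou \cite{LZ} constructed finite-time blow-up in three dimensions. We know of no earlier finite-time blow-up result for the fully parabolic planar system with a nontrivial buoyancy force.

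\subsection{Main results}

We consider
\begin{equation}\label{KSNS}
\left\{\begin{aligned}
&n_t+u\cdot\nabla n=\Delta n-\nabla\cdot(n\nabla c),&&x\in\Om,\ t>0,\\
&c_t+u\cdot\nabla c=\Delta c-c+n,&&x\in\Om,\ t>0,\\
&u_t+(u\cdot\nabla)u=\Delta u-\nabla P+n\nabla\phi,\quad\nabla\cdot u=0,&&x\in\Om,\ t>0,\\
&\partial_\nu n=\partial_\nu c=0,\quad u=0,&&x\in\pO,\ t>0,\\
&(n,c,u)(x,0)=(n_0,c_0,u_0)(x),&&x\in\Om.
\end{aligned}\right.
\end{equation}
Let $\cA=-\mathcal P\Delta$ be the Stokes operator in $L^2_\sigma(\Om)$, with $\mathcal P$ the Helmholtz projection. As in \cite{DWZ}, we assume throughout that $\phi\in W^{2,\infty}(\Om)$ and
\begin{equation}\label{data}
0\le n_0\in C^0(\oO),\quad m:=\into n_0>0,\qquad 0\le c_0\in W^{1,\infty}(\Om),\qquad u_0\in D(\cA).
\end{equation}
Then \eqref{KSNS} has a unique classical solution on a maximal interval $[0,\Tm)$; see Lemma \ref{local}.

\begin{theorem}\label{main}
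Let $\Om\subset\R^2$ be a bounded domain with smooth boundary, and let $\phi\in W^{2,\infty}(\Om)$.
\begin{itemize}
\item[(i)] If \eqref{data} holds with $m\le4\pi$, then $\Tm=\infty$.
\item[(ii)] For every $m>4\pi$ and every $u_0\in D(\cA)$ there are positive $n_0,c_0\in C^\infty(\oO)$ with $\into n_0=m$ such that $\Tm<\infty$ and $\limsup_{t\nearrow\Tm}\|n(\cdot,t)\|_{L^\infty(\Om)}=\infty$.
\end{itemize}
\end{theorem}

Part (ii) follows from an energy criterion. Write $\Om_r(x):=\Om\cap B_r(x)$. For $\delta\in(0,1]$ and $r_0>0$, let $\cN(m,\delta,r_0)$ be the set of nonnegative $n\in C^0(\oO)$ such that $\into n=m$ and
\begin{equation}\label{N}
\int_{\Om_{r_0}(x)\cup\Om_{r_0}(y)}n\le8\pi-2\delta\qquad\text{for all }x,y\in\oO.
\end{equation}
Condition \eqref{N} is automatic when $m\le8\pi-2\delta$.

\begin{theorem}\label{criterion}
Let $m>4\pi$, $\delta\in(0,1]$, $r_0>0$ and $u_0\in D(\cA)$. There are $K,C>0$, depending only on these quantities and on $\Om$ and $\phi$, such that all data \eqref{data} with $n_0\in\cN(m,\delta,r_0)$ and $\sE(n_0,c_0)\le-K$ satisfy
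\[
\Tm\le C\exp\left(\frac{\sE(n_0,c_0)}C\right).
\]
In particular, if $4\pi<m<8\pi$, then sufficiently negative initial energy alone forces finite-time blow-up.
\end{theorem}

Our last result shows that the uniform bound of \cite{DWZ} fails at the endpoint.

\begin{theorem}\label{growup}
Let $\Om$ be convex, with smooth boundary of everywhere positive curvature. Let $\phi$ be constant and $u_0=0$. There are positive $n_0,c_0\in C^1(\oO)$ with $\into n_0=4\pi$ such that $\Tm=\infty$ and $\limsup_{t\to\infty}\|n(\cdot,t)\|_{L^\infty(\Om)}=\infty$.
\end{theorem}

\begin{remark}
Theorem \ref{main} determines the exact range of masses for global solvability, for each $\Om$ and each $\phi$. In part (i) the new case is $m=4\pi$. Taking $\phi$ constant and $u_0=0$, we obtain all three theorems for \eqref{KS}.
\end{remark}

\begin{remark}
We do not decide whether unbounded solutions of mass $4\pi$ exist for nonconstant $\phi$ or in every domain. For $m\ge8\pi$, we do not know whether \eqref{N} can be dropped from Theorem \ref{criterion}.
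\end{remark}

\subsection{Proof strategy and organization of the paper}

The proof in \cite{DWZ} rests on the estimate $\into n^2\le C(1+\sD)$, whose constant degenerates as $m\nearrow4\pi$. We localize that estimate. Under \eqref{N} it can then fail only near one point $a\in\pO$, and we obtain
\begin{equation}\label{key}
\into\sigma^2n^2\le C,\qquad \sigma(x):=\min\{|x-a|,\ell\},\qquad \ell:=(1+\sD)^{-1/2}.
\end{equation}
This bound has two uses. First, since $u$ vanishes on $\pO$, Hardy's inequality compensates for the degeneracy of the weight. This gives a quasi-energy inequality that needs no bound on $\into n\ln n$ or $\into|\nabla c|^2$. Second, \eqref{key} controls the errors in a Pohozaev identity centred at $a$. The identity shows that very small balls around $a$ carry little more than mass $4\pi$, and this leads to
\[
-\sE\le C\ln(2+\sD).
\]

For $m\le4\pi$ the energy is bounded below, so $\sD$ is locally integrable in time. Some mass then stays in every interior ball, and the local estimate applies everywhere. For $m>4\pi$ the logarithmic inequality forces blow-up, as in \cite{W13}. The blow-up is so fast that the mass hardly moves, which preserves \eqref{N}. Theorem \ref{growup} comes from an expansion of the energy near boundary Dirac masses.

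Section \ref{sec:prelim} collects known tools, and Section \ref{sec:static} proves the estimates just described. Theorems \ref{main} and \ref{criterion} are proved in Section \ref{sec:proofs}, and Theorem \ref{growup} in Section \ref{sec:growup}. Appendix \ref{app} contains two routine regularity arguments.

\section{Preliminaries}\label{sec:prelim}

We write $\|\cdot\|_p$ for the norm of $L^p(\Om)$, and $\|f\|_{H^1}^2=\|\nabla f\|_2^2+\|f\|_2^2$. We set $d(x):=\operatorname{dist}(x,\pO)$ and $\ln_+:=\max\{\ln,0\}$. The constant $C$ may change from line to line.

\subsection{Local existence and extensibility}

\begin{lem}[{\cite[Lemmas 2.1 and 2.2]{DWZ}}]\label{local}
Assume \eqref{data}. There are $\Tm\in(0,\infty]$ and a unique classical solution of \eqref{KSNS} such that $n,c,u$ are of class $C^{2,1}$ in $\oO\times(0,\Tm)$ and
\[
(n,c,u)\in C^0\big([0,\Tm);C^0(\oO)\times W^{1,q}(\Om)\times D(\cA^\alpha)\big)\qquad\text{for all }q>2,\ \alpha\in(\tfrac12,1).
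\]
For $t>0$ we have $n,c>0$ in $\oO$ and $\into n=m$. If $\Tm<\infty$, then $\|n\|_\infty+\|c\|_{W^{1,q}}+\|\cA^\alpha u\|_2$ is unbounded on $(0,\Tm)$.
\end{lem}

The next two lemmas hold for every mass. They are proved in Appendix \ref{app}.

\begin{lem}\label{fluid}
{\rm(i)} If $T\le\Tm$ is finite, then $\int_0^T\|u\|_4^4\,dt<\infty$.

{\rm(ii)} There are $T_0,C>0$, depending only on $\Om,\phi,m,u_0$, such that $\|u(\cdot,t)\|_4\le C$ for all $t<\min\{T_0,\Tm\}$.
\end{lem}

\begin{lem}\label{cont}
If $\Tm<\infty$, then $\int_0^{\Tm}\|n\|_2^2\,dt=\infty$.
\end{lem}

\subsection{Boundary charts and some useful inequalities}

Let $B_r^+$ be the upper half of $B_r=B_r(0)$. By the Riemann mapping theorem and the Kellogg-Warschawski theorem, there are $R\in(0,1)$ and $C>0$ with the following property. For each $a\in\pO$ there is a smooth injective conformal map $\Phi:\overline{B_R^+}\to\oO$ that sends $B_R^+$ into $\Om$ and the flat part of $\partial B_R^+$ into $\pO$, and satisfies
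\begin{equation}\label{chart}
\tfrac12|y|\le|\Phi(y)-a|\le2|y|,\qquad\Om_{R/2}(a)\subset\Phi(B_R^+),\qquad\big\|\ln|\Phi'|\big\|_{C^1}\le C.
\end{equation}

The sharp Gagliardo-Nirenberg-Sobolev inequality \cite{DPD} states that $\pi\int f^6\le\int f^4\int|\nabla f|^2$ for $f\in H^1(\R^2)$. Suppose that $f\in H^1(\Om)$ vanishes outside a ball $B_r(x)$, with $r$ small. Then
\begin{equation}\label{GNS}
\into f^6\le\Gamma\into f^4\into|\nabla f|^2,\qquad\Gamma=\begin{cases}\frac1\pi&\text{if }B_r(x)\subset\Om,\\[1mm] \frac2\pi(1+Cr)&\text{in general.}\end{cases}
\end{equation}
The second case follows by applying the planar inequality to the even extension of $f\circ\Phi$; compare \cite[Lemma 2.5]{DWZ}. We also use the Moser-Trudinger inequality with the exact constant, due to Chang and Yang \cite{CY} (see also \cite{NSY}):
\begin{equation}\label{MT}
\ln\into e^f\le\frac1{8\pi}\into|\nabla f|^2+\frac1{|\Om|}\into f+C\qquad\text{for }f\in H^1(\Om).
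\end{equation}
The Neumann Green function $G$ of $1-\Delta$ satisfies the standard bounds
\begin{equation}\label{green}
C^{-1}\le G(x,y)\le C+C\big|\ln|x-y|\big|,\qquad|\nabla_xG(x,y)|\le\frac C{|x-y|}.
\end{equation}

\subsection{The free energy}

We call $(n,c)$ \emph{admissible} if $0<n\in C^1(\oO)$, $0\le c\in C^2(\oO)$ and $\partial_\nu c=0$ on $\pO$. For such a pair we set
\[
J:=\nabla n-n\nabla c,\qquad h:=\Delta c-c+n,\qquad v:=\into G(\cdot,y)n(y)\,dy,\qquad z:=c-v.
\]
Thus $\sD=\into|J|^2/n+\into h^2$. Since $\Delta z-z=h$ and $\partial_\nu z=0$,
\begin{equation}\label{z}
\|z\|_{H^2}\le C\sqrt\sD,\qquad\|\nabla z\|_4^2\le C\|z\|_{H^1}\sqrt\sD.
\end{equation}
Completing the square gives, for any $c\in H^1(\Om)$,
\begin{equation}\label{split}
\sE(n,c)=\sF(n)+\tfrac12\|z\|_{H^1}^2,\qquad\sF(n):=\sE(n,v).
\end{equation}

The following lemma separates a core of critical mass from the rest. For radial functions this idea is due to \cite{MW} and was refined in \cite{MLL}.

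\begin{lem}\label{core}
There is $C=C(\Om,m)$ such that, for every positive $n\in C^1(\oO)$ of mass $m$ and every nonempty open $E\subset\Om$ with $\int_En\le4\pi$,
\[
-\sF(n)\le C+C\int_{\Om\setminus E}n\ln_+n.
\]
In particular, $\sF\ge-C$ if $m\le4\pi$.
\end{lem}
\begin{proof}
We have $-\sF(n)=\into n(v-\ln n)-\frac12\|v\|_{H^1}^2$ and $\into v=m$. Put $M:=\int_En$. Jensen's inequality and \eqref{MT} give
\[
\int_En(v-\ln n)\le M\ln\Big(\frac1M\into e^v\Big)\le\frac12\|\nabla v\|_2^2+C.
\]
By \eqref{green} and Jensen's inequality, $\into e^{\beta v}\le C$ for some $\beta=\beta(\Om,m)\in(0,1)$. On $\Om\setminus E$ we use $\beta nv\le n\ln n+e^{\beta v}$, which gives $n(v-\ln n)\le\beta^{-1}(n\ln_+n+e^{\beta v})$.
\end{proof}

\section{Estimates in terms of the dissipation}\label{sec:static}

\subsection{A local estimate for the density}

We first localize \cite[Lemmas 3.4 and 3.5]{DWZ}. The functions $f$ and $H$ below are taken from there, and their use goes back to \cite{BCC}.

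\begin{lem}\label{eps}
Let $\delta\in(0,1]$. There are $r_\delta\in(0,1)$ and $C>0$, depending only on $\Om$ and $\delta$, with the following property. Let $(n,c)$ be admissible, $x\in\oO$ and $0<r\le r_\delta$. Suppose that
\begin{equation}\label{sub}
\int_{\Om_r(x)}n\le4\pi-\delta,\qquad\text{or}\qquad B_r(x)\subset\Om\ \text{ and }\int_{B_r(x)}n\le8\pi-2\delta.
\end{equation}
Then
\[
\int_{\Om_{r/4}(x)}n^2\le C\left(\sD+r^{-2}\right)\int_{\Om_r(x)}n.
\]
\end{lem}
\begin{proof}
Write $\Om_s=\Om_s(x)$ and put
\[
k:=\sD+r^{-2},\qquad f:=(n+k)^{\frac14}-k^{\frac14},\qquad H(s):=\frac{(\sqrt{s+k}-\sqrt k)^2}{2\sqrt{s+k}},\qquad X(s):=\int_{\Om_s}n^{\frac32}.
\]
Then $0\le f^4\le n$, $H'(s)=\frac s4(s+k)^{-3/2}$ and $0\le H(s)\le\frac s{2\sqrt{s+k}}\le\frac12\sqrt s$. Distinguishing large and bounded values of $n/k$, we see that for each $\eps>0$,
\begin{equation}\label{powers}
n^{\frac32}\le(1+\eps)f^6+C_\eps\sqrt k\,n,\qquad n^2\le Cf^8+Ckn.
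\end{equation}
Since $kr^2\ge1$ and $\int_{\Om_r}n\le8\pi$, we also have
\begin{equation}\label{sqrt}
\int_{\Om_r}\sqrt{n+k}\le Cr^2\sqrt k.
\end{equation}

Let $r/4\le s<s'\le r$ and $L:=r/(s'-s)\ge1$. Choose a Lipschitz function $0\le\chi\le1$ with $\chi=1$ on $B_s(x)$, $\chi=0$ outside $B_{s'}(x)$ and $|\nabla\chi|\le L/r$. From $\nabla n=J+n\nabla c$ we get
\[
4|\nabla f|^2=(n+k)^{-\frac34}\nabla f\cdot J+\nabla H(n)\cdot\nabla c.
\]
Multiplying by $\chi^2$ and integrating by parts, we obtain
\[
4\|\chi\nabla f\|_2^2=\into\chi^2\frac{\nabla f\cdot J}{(n+k)^{3/4}}+\into\chi^2H(n)(n-c-h)-2\into\chi H(n)\nabla\chi\cdot\nabla c.
\]
The first term on the right is at most $k^{-1/4}\sqrt\sD\,\|\chi\nabla f\|_2\le k^{1/4}\|\chi\nabla f\|_2$. Since $c\ge0$, the second is at most $\frac12X(s')+C\sqrt k$. For the third, note that
\[
2H(n)|\nabla c|\le\frac{|\nabla n|+|J|}{\sqrt{n+k}}\le4(n+k)^{\frac14}|\nabla f|+\frac{|J|}{\sqrt n}.
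\]
By \eqref{sqrt}, the third term is therefore at most $CLk^{1/4}\|\chi\nabla f\|_2+CL\sqrt k$. Moreover, \eqref{sqrt} gives $\|f\nabla\chi\|_2^2\le CL^2\sqrt k$. Young's inequality now yields
\begin{equation}\label{grad}
\|\nabla(\chi f)\|_2^2\le\frac{1+\eps}8X(s')+C_\eps L^2\sqrt k.
\end{equation}

If $r_\delta$ is small, then in either case of \eqref{sub}, inequality \eqref{GNS} gives
\[
\into(\chi f)^6\le\Big(8-\frac\delta\pi\Big)\|\nabla(\chi f)\|_2^2.
\]
Fix $\eps$ so that $\vartheta:=(1+\eps)^2(1-\frac\delta{8\pi})<1$. By \eqref{powers} and \eqref{grad},
\[
X(s)\le\vartheta X(s')+\frac{Cr^2\sqrt k}{(s'-s)^2}\qquad\text{for }\frac r4\le s<s'\le r.
\]
The standard iteration lemma \cite[Chapter V, Lemma 3.1]{Gi} removes the first term on the right at the cost of a larger constant. Hence $X(r/2)\le C\sqrt k$.

Now take $s=r/4$ and $s'=r/2$. Then \eqref{grad} gives $\|\chi f\|_{H^1}^2\le C\sqrt k$. By the Gagliardo-Nirenberg inequality,
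\[
\into(\chi f)^8\le C\|\chi f\|_{H^1}^4\into(\chi f)^4\le Ck\int_{\Om_r}n.
\]
The second inequality in \eqref{powers} completes the proof.
\end{proof}

\subsection{A weighted estimate and its consequence for the coupling}

In the rest of this section, constants depend only on $\Om,m,\delta,r_0$, and in Lemma \ref{coupled} also on $\phi$.

\begin{lem}\label{weighted}
For every admissible pair with $n\in\cN(m,\delta,r_0)$ there is $a\in\pO$ such that \eqref{key} holds.
\end{lem}
\begin{proof}
We may assume that $r_0\le r_\delta$. Let $\lambda$ be the largest $r\in(0,r_0]$ for which
\[
\max_{b\in\pO}\int_{\Om_r(b)}n\le4\pi-\delta,
\]
and let $a$ attain this maximum for $r=\lambda$. Then either $\lambda=r_0$ or $\int_{\Om_\lambda(a)}n=4\pi-\delta$. Put $\rho(x):=\frac18\min\{|x-a|,r_0\}$.

We claim that \eqref{sub} holds with $r=\rho=\rho(x)$ for every $x\in\Om$. If $B_\rho(x)\subset\Om$, this follows from \eqref{N}. Otherwise $B_\rho(x)\subset B_{2\rho}(b)$ for some $b\in\pO$, which proves the claim if $2\rho\le\lambda$. In the remaining case, $\lambda<2\rho<r_0$ and $\lambda+\rho<|x-a|$. Thus $\Om_\rho(x)$ is disjoint from $\Om_\lambda(a)$, and the latter set has mass $4\pi-\delta$. By \eqref{N}, $\Om_\rho(x)$ has mass at most $4\pi-\delta$. The claim follows.

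We have $\sigma(x)^2(\sD+\rho(x)^{-2})\le C$, and $\sigma\le2\sigma(x)$ on $B_{\rho(x)}(x)$. Lemma \ref{eps} therefore gives
\[
\int_{\Om_{\rho(x)/4}(x)}\sigma^2n^2\le C\int_{\Om_{\rho(x)}(x)}n\qquad\text{for all }x\in\Om.
\]
Multiply by $\rho(x)^{-2}$ and integrate over $x\in\Om$. Since $\rho$ is $\frac18$-Lipschitz, $|x-y|<\rho(x)$ implies $\frac12\rho(y)\le\rho(x)\le2\rho(y)$, and $|x-y|<\rho(y)/8$ implies $|x-y|<\rho(x)/4$. Also $|\Om_r(y)|\ge r^2/C$ for $r\le1$. Fubini's theorem gives $\into\sigma^2n^2\le Cm$.
\end{proof}

\begin{lem}\label{hardy}
Let $(n,c)$ be admissible with $n\in\cN(m,\delta,r_0)$. If $w\in C^1(\oO;\R^2)$ vanishes on $\pO$, then
\[
\into\left(n+|\nabla c|^2\right)|w|^2\le C\|\nabla w\|_2^2+C\|w\|_4^2\sqrt{1+\sD}\,\big(1+\|z\|_{H^1}\big).
\]
\end{lem}
\begin{proof}
Take $a$ from Lemma \ref{weighted}. If $|y-x|<\frac12|x-a|$, then $\sigma(y)\ge\frac12\sigma(x)$. Splitting the integral for $\nabla v$ accordingly and using \eqref{green}, we find
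\[
|\nabla v(x)|\le\frac C{|x-a|}+\frac{Cg(x)}{\sqrt{\sigma(x)}},\qquad g(x):=\into\frac{\sqrt{\sigma(y)}\,n(y)}{|x-y|}\,dy.
\]
By the Hardy-Littlewood-Sobolev and H\"older inequalities,
\[
\|g\|_4\le C\|\sqrt\sigma\,n\|_{4/3}\le C\|\sigma n\|_2^{1/2}\|n\|_1^{1/2}\le C.
\]
Since $d(x)\le|x-a|$, it follows that
\[
n+|\nabla v|^2\le\frac C{d^2}+\Big(\frac1d+\frac1\ell\Big)g_1,\qquad g_1:=\sigma n+Cg^2,\qquad\|g_1\|_2\le C.
\]
Hardy's inequality gives $\|w/d\|_2\le C\|\nabla w\|_2$. Together with the embedding $W_0^{1,1}\hookrightarrow L^2$, it also gives
\[
\big\||w|^2/d\big\|_2\le C\into\Big(\frac{|w||\nabla w|}d+\frac{|w|^2}{d^2}\Big)\le C\|\nabla w\|_2^2.
\]
Therefore $\into(n+|\nabla v|^2)|w|^2\le C\|\nabla w\|_2^2+C\ell^{-1}\|w\|_4^2$. Finally, $\into|\nabla z|^2|w|^2\le\|\nabla z\|_4^2\|w\|_4^2$, and \eqref{z} applies.
\end{proof}

\subsection{A logarithmic energy-dissipation inequality}

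The next proposition is a nonradial counterpart of \cite[Proposition 1.1]{MLL}. Its proof uses the symmetrization of the interaction term familiar from the parabolic-elliptic theory \cite{Na,SS}.

\begin{prop}\label{log}
Every admissible pair with $n\in\cN(m,\delta,r_0)$ satisfies
\[
\tfrac12\|z\|_{H^1}^2-\sE(n,c)=-\sF(n)\le C\ln(2+\sD).
\]
\end{prop}
\begin{proof}
\emph{Step 1: reflection.} Take $a$ from Lemma \ref{weighted} and the chart $\Phi$ at $a$. Define $\tilde n:=|\Phi'|^2\,n\circ\Phi$ and $\tilde v:=v\circ\Phi$, and extend these functions and $|\Phi'|$ evenly to $B_R$. Then $\tilde n$ is Lipschitz, $\int_{B_R}\tilde n\le2m$, and $-\Delta\tilde v=\tilde n-|\Phi'|^2\tilde v$ in $B_R$.

By \eqref{green}, $\|v\|_4\le C$. Hence the difference between $\tilde v$ and the Newtonian potential of $\tilde n\mathbf 1_{B_R}$ is bounded in $L^4(B_R)$, and so is its Laplacian. Interior elliptic estimates give
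\begin{equation}\label{newton}
\nabla\tilde v(y)=-\frac1{2\pi}\int_{B_R}\frac{y-y'}{|y-y'|^2}\tilde n(y')\,dy'+O(1)\qquad\text{for }y\in B_{R/2}.
\end{equation}

\emph{Step 2: a Pohozaev identity.} Put $N(r):=\int_{B_r}\tilde n$ and $r_1:=\frac14\min\{R,\ell^2\}$. Fix $\chi\in C_0^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. For $0<r\le r_1$ let $\xi(y):=y\chi(y/r)$. We compute
\[
I:=\int_{B_R}\xi\cdot(\nabla\tilde n-\tilde n\nabla\tilde v)
\]
in two ways. In $B_R^+$ we have
\[
\nabla\tilde n-\tilde n\nabla\tilde v=\tilde n\nabla\big[(\ln n-c+z)\circ\Phi+2\ln|\Phi'|\big].
\]
Moreover, $\Phi(B_{2r}^+)\subset\Om_{4r}(a)$, and $\sigma=|x-a|\le4r$ on this set. By \eqref{key} and \eqref{z},
\begin{align*}
|I|&\le C\int_{\Om_{4r}(a)}\sigma\big(|J|+n|\nabla z|+n\big)\\
&\le Cr\sqrt\sD+C\|\sigma n\|_2\,r^{1/2}\|\nabla z\|_4+Cr\le C\frac{\sqrt r}\ell.
\end{align*}
On the other hand, \eqref{newton} and symmetrization give
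\[
I=-\int_{B_R}\tilde n\,\nabla\cdot\xi+\frac1{4\pi}\int_{B_R}\int_{B_R}\frac{(\xi(y)-\xi(y'))\cdot(y-y')}{|y-y'|^2}\,\tilde n(y)\tilde n(y')\,dy\,dy'+O(r).
\]
The kernel equals $1$ on $B_r\times B_r$. Elsewhere it is bounded in absolute value by $Cr/\max\{|y|,|y'|\}$, because $|\nabla\xi|\le C$ and $\xi$ is supported in $B_{2r}$. Similarly, $\nabla\cdot\xi=2$ in $B_r$ and $|\nabla\cdot\xi|\le Cr/|y|$ outside. Consequently,
\[
2\big(N(r)-8\pi\big)_+\le\Big|\frac{N(r)^2}{4\pi}-2N(r)\Big|\le C\int_{B_R\setminus B_r}\frac r{|y|}\,\tilde n(y)\,dy+C\frac{\sqrt r}\ell.
\]
Integrating against $dr/r$ and using $r_1\le\ell^2$, we obtain
\begin{equation}\label{excess}
\int_0^{r_1}\big(N(r)-8\pi\big)_+\frac{dr}r\le C.
\end{equation}

\emph{Step 3: conclusion.} Let $r_*$ be the largest $r\in(0,r_1]$ with $N(r)\le8\pi$, and let $E:=\Phi(B_{r_*}^+)$. Then $\int_En\le4\pi$. By Fubini's theorem and \eqref{excess},
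\[
\int_{B_{r_1}\setminus B_{r_*}}\tilde n\ln\frac{r_1}{|y|}\,dy=\int_{r_*}^{r_1}\big(N(r)-8\pi\big)\frac{dr}r\le C.
\]
By \eqref{chart}, $\sigma(\Phi(y))\ge|y|/2$ for $y\in B_{r_1}^+$, and $\sigma\ge r_1/2$ outside $\Phi(B_{r_1}^+)$. Hence
\[
\int_{\Om\setminus E}n\ln\frac1\sigma\le C+m\ln\frac2{r_1}\le C\ln(2+\sD).
\]
Since $\sigma\le1$, we have $n\ln_+n\le\sigma^2n^2+2n\ln\frac1\sigma$. The assertion now follows from \eqref{key} and Lemma \ref{core}.
\end{proof}

\subsection{Coupling the free energy to the fluid energy}

Along a solution of \eqref{KSNS} we set
\[
\sP:=\into\left(n+|\nabla c|^2\right)|u|^2,\qquad\sQ:=\sD+\sP.
\]

\begin{lem}\label{coupled}
There are $\Lambda,C>0$ such that $\sG:=\sE(n,c)+\Lambda\|u\|_2^2$ satisfies
\begin{equation}\label{quasi}
\sG'+\tfrac14\sQ\le C+C\|u\|_4^4\left(1+\|z\|_{H^1}^2\right)
\end{equation}
at each time $t\in(0,\Tm)$ at which $n(\cdot,t)\in\cN(m,\delta,r_0)$.
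\end{lem}
\begin{proof}
The first two equations read $n_t=\nabla\cdot(J-nu)$ and $c_t=h-u\cdot\nabla c$. Hence
\[
\sE'=\into n_t(\ln n-c)-\into c_th=-\sD+\into u\cdot(J+h\nabla c)\le-\tfrac12\sD+\tfrac12\sP.
\]
The fluid equation gives
\[
\frac d{dt}\|u\|_2^2+2\|\nabla u\|_2^2=2\into nu\cdot\nabla\phi\le C\sqrt\sP.
\]
Let $\Lambda$ be the constant of Lemma \ref{hardy}. Then $\sP\le\Lambda\|\nabla u\|_2^2+\Lambda Z$, where $Z:=\|u\|_4^2\sqrt{1+\sD}\,(1+\|z\|_{H^1})$. Therefore
\[
\sG'+\tfrac12\sD+2\sP\le\tfrac12\sP+C\sqrt\sP+2\Lambda Z\le\sP+C+\tfrac14\sD+C\|u\|_4^4\left(1+\|z\|_{H^1}^2\right).\qedhere
\]
\end{proof}

\section{Global existence and finite-time blow-up}\label{sec:proofs}

\subsection{Masses up to $4\pi$}

\begin{proof}[Proof of Theorem \ref{main}(i)]
Suppose that $m\le4\pi$ and $T:=\Tm<\infty$. At all times $n\in\cN(m,1,1)$. By Lemma \ref{core} and \eqref{split}, there is $\mathcal M$ such that $1+\frac12\|z\|_{H^1}^2\le\sG+\mathcal M$. Thus \eqref{quasi} gives
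\[
\sG'+\tfrac14\sQ\le C\left(1+\|u\|_4^4\right)(\sG+\mathcal M).
\]
Lemma \ref{fluid}(i) and Gronwall's inequality yield
\begin{equation}\label{finite}
\sup_{0<t<T}\|z\|_{H^1}<\infty,\qquad\int_0^T\sD\,dt<\infty.
\end{equation}

We next show that no interior ball can be emptied. Let $\psi\in C_0^\infty(\Om)$ with $\into\psi^2=1$, and put $V:=u+\nabla c$. Since $n_t=\nabla\cdot(\nabla n-nV)$,
\[
\frac d{dt}\into\psi^2\ln n=\into(\psi\nabla\ln n-2\nabla\psi)\cdot(\psi\nabla\ln n-\psi V)\ge-\frac14\into|2\nabla\psi-\psi V|^2.
\]
Lemma \ref{hardy} with $w=(\psi,0)$ and \eqref{finite} give $\into\psi^2|\nabla c|^2\le C\sqrt{1+\sD}$. By \eqref{finite} and Lemma \ref{fluid}(i), the right-hand side above is therefore integrable over $(0,T)$. Jensen's inequality gives
\[
\inf_{T/2<t<T}\into\psi^2n\ge\inf_{T/2<t<T}\exp\Big(\into\psi^2\ln n\Big)>0.
\]

Fix two disjoint closed balls in $\Om$. By the last estimate, there is $\delta\in(0,1]$ such that each of them carries mass at least $\delta$ for all $t\in(T/2,T)$. If $r\le r_\delta$ is small, every ball of radius $r$ misses one of the two, and so it carries mass at most $4\pi-\delta$. Lemma \ref{eps} and a finite covering of $\oO$ give $\into n^2\le C(1+\sD)$ on $(T/2,T)$. In view of \eqref{finite}, this contradicts Lemma \ref{cont}.
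\end{proof}

\subsection{Masses above $4\pi$}

\begin{proof}[Proof of Theorem \ref{criterion}]
Take $T_0$ from Lemma \ref{fluid}(ii). Let $T$ be the supremum of all $\tau<\min\{T_0,\Tm\}$ such that $n(\cdot,t)\in\cN(m,\delta/2,r_0/2)$ for $t\in[0,\tau]$. By continuity, $T>0$. We use the results of Section \ref{sec:static} for this larger class. None of the constants below depends on $(n_0,c_0)$.

The function $Y:=-\sG$ is continuous on $[0,T)$. Since $Y\le-\sE$, Proposition \ref{log} gives
\[
Y+\tfrac12\|z\|_{H^1}^2\le C_1\ln(2+\sQ)\qquad\text{on }(0,T).
\]
At times when $Y\ge0$, this bound, \eqref{quasi} and Lemma \ref{fluid}(ii) imply
\[
Y'\ge\tfrac14\sQ-C_2\ln(2+\sQ),\qquad\sQ\ge e^{Y/C_1}-2.
\]
Hence there is $Y_*>0$ such that
\begin{equation}\label{ODE}
Y'\ge\tfrac18\sQ\quad\text{and}\quad\sQ\ge\tfrac12e^{Y/C_1}\qquad\text{whenever }Y\ge Y_*.
\end{equation}
For large $K$ we have $Y(0)=-\sE(n_0,c_0)-\Lambda\|u_0\|_2^2>Y_*$. Then $Y$ increases, and \eqref{ODE} holds throughout $(0,T)$. It follows that
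\begin{align}
T&\le16\int_0^Te^{-Y/C_1}Y'\,dt\le16C_1e^{-Y(0)/C_1},\label{time}\\
\int_0^T\sqrt\sQ\,dt&\le8\sqrt2\int_0^Te^{-Y/(2C_1)}Y'\,dt\le16\sqrt2\,C_1e^{-Y(0)/(2C_1)}.\label{length}
\end{align}

Given $x,y\in\oO$, choose $0\le\psi\le1$ with $|\nabla\psi|\le2/r_0$, equal to $1$ on $B_{r_0/2}(x)\cup B_{r_0/2}(y)$ and to $0$ outside $B_{r_0}(x)\cup B_{r_0}(y)$. Then
\[
\Big|\frac d{dt}\into n\psi\Big|=\Big|\into(J-nu)\cdot\nabla\psi\Big|\le\frac2{r_0}\sqrt{2m\sQ}.
\]
Enlarge $K$ so that \eqref{time} gives $T<T_0$, and \eqref{length} gives $\frac2{r_0}\int_0^T\sqrt{2m\sQ}\,dt\le\frac\delta2$. Then
\[
\int_{\Om_{r_0/2}(x)\cup\Om_{r_0/2}(y)}n(\cdot,t)\le8\pi-\tfrac32\delta\qquad\text{for all }x,y\in\oO,\ t<T.
\]
If $T<\Tm$, continuity would keep $n$ in $\cN(m,\delta/2,r_0/2)$ beyond time $T$, contrary to the definition of $T$. Thus $T=\Tm$, and \eqref{time} is the asserted bound.
\end{proof}

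\begin{proof}[Proof of Theorem \ref{main}(ii)]
Fix $a\in\pO$ and $M$ with $4\pi<M<\min\{m,5\pi\}$. For small $\eps>0$, choose $\omega_\eps\in C_0^\infty(\Om_\eps(a))$ with $0\le\omega_\eps\le C\eps^{-2}$ and $\into\omega_\eps=1$. Set
\[
n_0:=M\omega_\eps+\frac{m-M}{|\Om|},\qquad c_0:=\into G(\cdot,y)n_0(y)\,dy.
\]
Both functions are smooth and positive. Moreover, $n_0\in\cN(m,1,r_0)$ for some $r_0$ independent of $\eps$.

Let $\tilde c:=2\ln\frac{(1+\operatorname{diam}\Om)^2}{\eps^2+|x-a|^2}\ge0$. The length of $\Om\cap\partial B_r(a)$ is at most $\pi r+Cr^2$, so that
\[
\tfrac12\|\tilde c\|_{H^1}^2\le8\pi\ln\tfrac1\eps+C.
\]
Also $\into n_0\ln n_0\le2M\ln\frac1\eps+C$ and $\into n_0\tilde c\ge4M\ln\frac1\eps-C$. By \eqref{split},
\[
\sE(n_0,c_0)=\sF(n_0)\le\sE(n_0,\tilde c)\le-2(M-4\pi)\ln\tfrac1\eps+C.
\]
For small $\eps$, Theorem \ref{criterion} gives $\Tm<\infty$. By Lemma \ref{cont}, $n$ is unbounded.
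\end{proof}

\section{Infinite-time blow-up at the critical mass}\label{sec:growup}

In this section $\Om$ is convex, its boundary curvature satisfies $\kappa\ge\kappa_0>0$, and $m=4\pi$. Since $\phi$ is constant and $u_0=0$, we have $u\equiv0$ and $\sE'=-\sD$. We construct an invariant region that contains no steady state.

For $f\in C^0(\oO)$ let $\mu_f$ be the probability measure $e^fdx/\into e^f$. By Jensen's inequality,
\begin{equation}\label{I}
\sE(n,c)\ge\sI(c):=\tfrac12\|c\|_{H^1}^2-4\pi\ln\into e^c+4\pi\ln4\pi,
\end{equation}
with equality if $n\,dx=4\pi\mu_c$.

\subsection{Onofri's functional and concentration}

For $w\in H^1(\mathbb S^2)$ let $\langle w\rangle$ denote its mean. Onofri's inequality \cite{On} states that
\[
\ln\langle e^w\rangle\le\frac1{16\pi}\int_{\mathbb S^2}|\nabla w|^2+\langle w\rangle.
\]
If $e^w$ has its centre of mass at the origin, then by Aubin's inequality \cite{Au} the factor $\frac1{16\pi}$ may be replaced by $\frac3{64\pi}$, at the cost of an additive constant.

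Let $\Psi$ be a conformal map of $\Om$ onto the upper hemisphere, with Jacobian $e^{\theta_\Psi}$. The curvature equations read
\[
-\Delta\theta_\Psi=2e^{\theta_\Psi}\quad\text{in }\Om,\qquad\partial_\nu\theta_\Psi=-2\kappa\quad\text{on }\pO.
\]
For $f\in C^1(\oO)$, let $w$ be the even extension of $(f-\theta_\Psi)\circ\Psi^{-1}$ to $\mathbb S^2$. Integration by parts shows that, for a suitable constant $C_0$,
\begin{equation}\label{O}
\sO(f):=\frac12\into|\nabla f|^2+2\int_{\pO}\kappa f-4\pi\ln\into e^f+C_0=4\pi\Big(\frac1{16\pi}\int_{\mathbb S^2}|\nabla w|^2+\langle w\rangle-\ln\langle e^w\rangle\Big).
\end{equation}
Thus $\sO\ge0$ and $\sO(\theta_\Psi)=0$. In particular $C_0$ is determined by $\min\sO=0$, so it does not depend on $\Psi$. Applying \eqref{O} with $\Psi$ and with $\Psi\circ\varphi$, we get
\begin{equation}\label{inv}
\sO\big(f\circ\varphi+2\ln|\varphi'|\big)=\sO(f)\qquad\text{for every conformal automorphism }\varphi\text{ of }\Om.
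\end{equation}

Fix a Riemann map $\Xi$ of $\Om$ onto the unit disk $\mathbb D$. It extends to a smooth diffeomorphism of the closures. For $q\in\mathbb D$ put
\[
\zeta_q:=\frac{\Xi-q}{1-\bar q\,\Xi},\qquad\Psi_q:=\frac{(2\zeta_q,\,1-|\zeta_q|^2)}{1+|\zeta_q|^2},\qquad\theta_q:=\theta_{\Psi_q}.
\]
Let $\eps:=1-|q|$ and $b:=\Xi^{-1}(q/|q|)$, where $b\in\pO$ is arbitrary if $q=0$. Since $3|1-\bar q\,\Xi|\ge\eps+|\Xi-\Xi(b)|$,
\begin{equation}\label{bubble}
e^{\theta_q(x)}\le4|\zeta_q'(x)|^2\le\frac{C\eps^2}{(\eps+|x-b|)^4}.
\end{equation}

For $c\in C^1(\oO)$, let $p(c):=\into x\,d\mu_c$ and $\lambda(c):=d(p(c))>0$. Let $a(c)\in\pO$ be a point nearest to $p(c)$, so that
\begin{equation}\label{bary}
\into(x-a(c))\,d\mu_c=-\lambda(c)\,\nu(a(c)).
\end{equation}

\begin{lem}\label{moment}
For each $L>0$ there is $C>0$ such that, if $c,\psi\in C^1(\oO)$ satisfy $\|\psi\|_\infty\le L$ and $\sO(c+\psi)\le L$, then
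\[
\into|x-a(c)|^{3/2}\,d\mu_c\le C\lambda(c)^{3/2}.
\]
\end{lem}
\begin{proof}
Let $f:=c+\psi$. We use Hersch's centring argument \cite{He}. The map $q\mapsto\into2\zeta_q(1+|\zeta_q|^2)^{-1}d\mu_f$ extends continuously to $\overline{\mathbb D}$ and equals $-q$ on the circle. Hence it vanishes at some $q\in\mathbb D$. For $\Psi=\Psi_q$, the even function $e^w$ then has its centre of mass at the origin.

Aubin's inequality and \eqref{O} give $\int_{\mathbb S^2}|\nabla w|^2\le C$. Adding a constant to $f$, we may assume that $\langle e^w\rangle=1$, so that $\langle w\rangle\le0$. Onofri's inequality then gives $\langle e^{6w}\rangle\le C$. Since $\mu_c\le e^{2L}\mu_f$, H\"older's inequality yields
\[
\into g\,d\mu_c\le C\Big(\into g^{6/5}e^{\theta_q}\Big)^{5/6}\qquad\text{for all measurable }g\ge0.
\]
With \eqref{bubble}, we obtain
\[
\into|x-b|^{3/2}\,d\mu_c\le C\eps^{3/2},\qquad\mu_c(\{d<\eta\eps\})\le C\eta^{5/6}\quad\text{for }\eta\in(0,1).
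\]
The function $d$ is concave because $\Om$ is convex. The second estimate, with a small fixed $\eta$, therefore gives $\lambda(c)\ge\into d(x)\,d\mu_c\ge\eps/C$. The first gives $|a(c)-b|\le2|p(c)-b|\le C\eps$. The assertion follows.
\end{proof}

\subsection{An energy barrier without steady states}

If $g\in L^4(\Om)$ and $\into g=4\pi=2\int_{\pO}\kappa$, then the problem
\begin{equation}\label{psi}
-\Delta\psi=g\quad\text{in }\Om,\qquad\partial_\nu\psi=-2\kappa\quad\text{on }\pO
\end{equation}
is solvable, and $\|\nabla\psi\|_{C^{1/2}}\le C(1+\|g\|_4)$. For $a\in\pO$ let $g_a:=4\pi G(\cdot,a)$, and let $\psi_a$ be the solution for $g=g_a$ with $\psi_a(a)=0$. The functions $\psi_a$ are uniformly bounded in $C^{1,1/2}(\oO)$.

We have $\into\nabla c\cdot\nabla\psi_a+2\int_{\pO}\kappa c=\into cg_a$. Expanding the squares therefore gives
\begin{equation}\label{expand}
\sI(c)=W(a)+\sO(c+\psi_a)+\tfrac12\|c-g_a\|_2^2+4\pi\ln\into e^{\psi_a}d\mu_c
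\end{equation}
for all $c\in C^1(\oO)$ and $a\in\pO$. Here $W$ is a bounded function on $\pO$ that does not depend on $c$. Put $W_*:=\inf W$.

\begin{lem}\label{barrier}
There is $\lambda_0\in(0,1/\kappa_0)$ such that every $c\in C^1(\oO)$ with $\sI(c)\le W_*+1$ and $\lambda(c)\le\lambda_0$ has the following properties.
\begin{itemize}
\item[(i)] $\sI(c)\ge W_*+\kappa_0\lambda(c)$.
\item[(ii)] $c$ does not solve $-\Delta c+c=4\pi e^c/\into e^c$ with $\partial_\nu c=0$.
\end{itemize}
\end{lem}
\begin{proof}
Write $a=a(c)$ and $\lambda=\lambda(c)$. By \eqref{expand}, $\sO(c+\psi_a)\le C$, so Lemma \ref{moment} applies. Together with \eqref{bary} and $\partial_\nu\psi_a=-2\kappa$, it gives
\[
\ln\into e^{\psi_a}d\mu_c\ge\into\psi_a\,d\mu_c=2\kappa(a)\lambda+O(\lambda^{3/2}).
\]
For small $\lambda_0$, (i) now follows from \eqref{expand}.

For (ii) we use an identity of Kazdan-Warner type \cite{KW}. Suppose that $c$ is a solution, and put $n:=4\pi e^c/\into e^c$. Then $c$ is smooth, $\into c=4\pi$, and $\|c\|_4\le C$ by \eqref{green}. Let $\psi$ solve \eqref{psi} with $g=c$. The function $f:=c+\psi$ satisfies $-\Delta f=n$ and $\partial_\nu f=-2\kappa$.

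With $\alpha:=\Xi(a)$, consider the holomorphic vector field
\[
\xi:=\frac{\bar\alpha\,\Xi^2-\alpha}{2\,\Xi'}.
\]
It is tangent to $\pO$, and $\xi(x)=x-a+O(|x-a|^2)$ uniformly in $a$. Differentiate \eqref{inv} along its flow, which leaves $\into e^f$ unchanged. With $\eta:=\xi\cdot\nabla f+\nabla\cdot\xi$, we get
\[
0=\into\nabla f\cdot\nabla\eta+2\int_{\pO}\kappa\eta=\into n\eta=\into\xi\cdot(n\nabla f-\nabla n)=4\pi\into\xi\cdot\nabla\psi\,d\mu_c.
\]
But $\xi\cdot\nabla\psi=(x-a)\cdot\nabla\psi(a)+O(|x-a|^{3/2})$. By \eqref{bary} and Lemma \ref{moment}, the last integral equals $2\kappa(a)\lambda+O(\lambda^{3/2})$. This is positive if $\lambda_0$ is small, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{growup}]
\emph{Initial data.} Choose $b\in\pO$ with $W(b)<W_*+\kappa_0\lambda_0$. Let $q\to\Xi(b)$ radially, and put $c_q:=\theta_q-\psi_b+C_q$, where the constant $C_q$ is fixed by $\into c_q=4\pi$. Then $\sO(c_q+\psi_b)=0$. By \eqref{bubble}, $e^{\theta_q}dx\rightharpoonup2\pi\delta_b$ and $\mu_{c_q}\rightharpoonup\delta_b$.

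The function $c_q-g_b$ has mean zero and solves the homogeneous Neumann problem for
\[
-\Delta(c_q-g_b)=2e^{\theta_q}-4\pi\delta_b.
\]
The solution operator is compact from measures into $L^2(\Om)$, so $\|c_q-g_b\|_2\to0$. Thus $\sI(c_q)\to W(b)$ by \eqref{expand}, and $\lambda(c_q)\to0$. Moreover, $(1-\Delta)c_q=2e^{\theta_q}+(c_q-g_b)$ with $\partial_\nu c_q=0$. Hence $c_q\ge4\pi\inf G-C\|c_q-g_b\|_2$, which is eventually positive.

We may therefore fix $q$ such that $c_0:=c_q$ and $n_0:=4\pi e^{c_0}/\into e^{c_0}$ are positive and satisfy
\[
\sE(n_0,c_0)=\sI(c_0)<W_*+\kappa_0\lambda_0,\qquad\lambda(c_0)<\lambda_0.
\]

\emph{The solution is unbounded.} It is global by Theorem \ref{main}(i). By \eqref{I}, $\sI(c(\cdot,t))\le\sE(n_0,c_0)$ for all $t$. The function $t\mapsto\lambda(c(\cdot,t))$ is continuous, and by Lemma \ref{barrier}(i) it never takes the value $\lambda_0$. So it stays below $\lambda_0$.

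Since $\sE$ is bounded below, there are times $t_j\to\infty$ at which $\sD\to0$. Suppose that $n$ is bounded. Then $v$ is bounded in $W^{2,4}(\Om)$, and $z(\cdot,t_j)\to0$ in $H^2(\Om)$. Along a subsequence, $c(\cdot,t_j)$ converges uniformly and in $H^1(\Om)$ to some $c_\infty\in C^1(\oO)$.

Next, $4\into e^c|\nabla\sqrt{ne^{-c}}|^2\le\sD$. By Poincar\'e's inequality, $\sqrt{ne^{-c}}$ tends to a constant in $L^2(\Om)$ along this subsequence. Hence $n(\cdot,t_j)\to4\pi e^{c_\infty}/\into e^{c_\infty}$ in $L^1(\Om)$, and $c_\infty$ solves the problem in Lemma \ref{barrier}(ii). But $\sI(c_\infty)\le W_*+1$ and $\lambda(c_\infty)\le\lambda_0$, which contradicts that lemma.
\end{proof}

\appendix
\section{Fluid estimates and the continuation criterion}\label{app}

\begin{proof}[Proof of Lemma \ref{fluid}]
We use $D(\cA^{1/4})\hookrightarrow L^4$, $D(\cA^{5/8})\hookrightarrow L^\infty$ and $\|\cA^{1/2}w\|_2=\|\nabla w\|_2$. By duality and analyticity of the Stokes semigroup,
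\[
\|e^{-t\cA}\mathcal Pf\|_4\le Ct^{-7/8}\|f\|_1,\qquad\|e^{-t\cA}\mathcal P\nabla\cdot F\|_4\le Ct^{-3/4}\|F\|_2.
\]
Hence $U(t):=\int_0^te^{-(t-s)\cA}\mathcal P(n\nabla\phi)\,ds$ satisfies $\|U(t)\|_4\le Ct^{1/8}$, with $C=C(\Om,\phi,m)$. Duhamel's formula gives
\[
\|u(t)\|_4\le C\|\cA^{1/4}u_0\|_2+Ct^{1/8}+Ct^{1/4}\sup_{s\le t}\|u(s)\|_4^2,
\]
and (ii) follows by continuity.

For (i), the function $w:=u-U$ solves $w_t+\cA w=-\mathcal P(u\cdot\nabla)u$. Ladyzhenskaya's inequality $\|w\|_4^2\le C\|w\|_2\|\nabla w\|_2$ gives
\[
\frac12\frac d{dt}\|w\|_2^2+\|\nabla w\|_2^2=\into\big((u\cdot\nabla)w\big)\cdot U\le\frac12\|\nabla w\|_2^2+C\|U\|_4^4\left(1+\|w\|_2^2\right).
\]
Thus $w\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1)\subset L^4(0,T;L^4)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{cont}]
Suppose that $T:=\Tm<\infty$ and $n\in L^2(\Om\times(0,T))$. Test the second equation by $c-\Delta c$. Since $\|\nabla c\|_4^2\le C\|c\|_{H^1}\|c-\Delta c\|_2$, we get
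\[
\frac d{dt}\|c\|_{H^1}^2+\|c-\Delta c\|_2^2\le C\|n\|_2^2+C\|u\|_4^4\|c\|_{H^1}^2.
\]
By Lemma \ref{fluid}(i), $c\in L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$. Next,
\[
\frac d{dt}\|n\|_2^2+2\|\nabla n\|_2^2=-\into n^2\Delta c\le\|\nabla n\|_2^2+C\left(1+\|\Delta c\|_2^2\right)\|n\|_2^2,
\]
so $\|n\|_2$ is bounded on $(0,T)$.

For the planar Navier-Stokes equations with $u_0\in D(\cA)$, a force bounded in $L^2(\Om)$ gives a bound for $\|\cA^\alpha u\|_2$ for each $\alpha\in(\frac12,1)$; see \cite[Lemma 3.4(ii)]{WW} or \cite[Lemma 2.9]{DWZ}. In particular, $u$ is bounded. Then $n-u\cdot\nabla c$ is bounded in $L^2(\Om)$, and the smoothing estimates for the Neumann heat semigroup bound $c$ in $W^{1,q}(\Om)$ for every $q<\infty$. The same estimates give, for $t<T$,
\[
\sup_{s\le t}\|n\|_\infty\le C+C\sup_{s\le t}\|n(u+\nabla c)\|_3\le C+C\sup_{s\le t}\|n\|_4\le C+C\sup_{s\le t}\|n\|_\infty^{1/2}.
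\]
So $n$ is bounded as well, which contradicts Lemma \ref{local}.
\end{proof}

\end{document}
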